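\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\haus}{\mathcal H}
\newcommand{\Fr}{\mathcal F}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\vcd}{vcd}

\begin{document}

\title[Dimension rigidity of limit sets]{Dimension rigidity of limit sets in complex and quaternionic hyperbolic spaces}
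\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be the limit set of a geometrically finite group acting on complex hyperbolic $n$-space. If $\Lambda$ has topological dimension $d\ge n$, then an inequality of Gromov shows that its Hausdorff dimension is at least $d+1$. We settle the equality case: it occurs precisely when the group acts as a lattice on a complex hyperbolic subspace. Together with the theorem of Bonk--Kleiner, this completes the extension of Bowen's rigidity theorem to convex cocompact complex hyperbolic groups. We prove the corresponding statement in quaternionic hyperbolic $n$-space for $d\ge 3n$. Both results follow from a general position theorem for limit sets at the critical dimension, which also yields connectivity of the domain of discontinuity. As an application, for $n\ge3$, a convex cocompact subgroup of $\mathrm{PSp}(n,1)$ which is not a lattice has virtual cohomological dimension at most $4n-3$.
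\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Hausdorff dimension of a compact metric space is at least its topological dimension. For limit sets of discrete groups, equality is a rigid phenomenon: Bowen \cite{Bowen} proved that the limit circle of a quasi-Fuchsian closed surface group has Hausdorff dimension one only if it is round. On the boundary of complex hyperbolic space the situation changes above the middle dimension. The contact structure forces a gap of at least one between the two dimensions, so that the classical equality never occurs. The natural rigidity problem is then to determine the groups for which the gap is exactly one.

In this paper we solve this problem for geometrically finite groups, together with its quaternionic counterpart in small codimension. Nothing is assumed about the isomorphism type of the group or the homeomorphism type of its limit set.

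\subsection{Topological and Hausdorff dimension of limit sets}

Let $\F\in\{\C,\Hq\}$ and $n\geq2$, and let $X=\Hyp^n_\F$ have sectional curvature in $[-4,-1]$. We write $G$ for the identity component of its isometry group, that is, $\mathrm{PU}(n,1)$ or $\mathrm{PSp}(n,1)$. For a discrete subgroup $\Gamma<G$, let $\Lambda\subseteq\partial X$ be its limit set and $\delta(\Gamma)$ its critical exponent. We denote by $\dim$ the topological dimension and by $\dim_H$ the Hausdorff dimension in a visual metric. If $\Gamma$ is non-elementary and geometrically finite, then $\delta(\Gamma)=\dim_H\Lambda$; see \cite{CI}.

Bowen's theorem has been extended in two directions. Yue \cite{Yue}, Bourdon \cite{Bourdon} and Besson--Courtois--Gallot \cite{BCG} treat actions of groups which are known beforehand to be isomorphic to rank one lattices. Bonk--Kleiner \cite{BK1,BK2} make no algebraic assumption. They show that a convex cocompact group acting on a $\mathrm{CAT}(-1)$ space with $\dim_H\Lambda=\dim\Lambda\geq1$ acts cocompactly on an isometrically embedded \emph{real} hyperbolic space. For geometrically finite groups in real hyperbolic space, see Kapovich \cite{Kap} and Das--Simmons--Urba\'nski \cite{DSU}.

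The latter results do not detect complex hyperbolic lattices. Indeed, Gromov \cite{Gromov} proved that a compact subset of $\partial\Hyp^n_\C$ of topological dimension $d\ge n$ has Hausdorff dimension at least $d+1$. His method gives the bound $d+3$ in $\partial\Hyp^n_\Hq$ when $d\ge3n$. To our knowledge, the limit sets attaining these bounds had not been determined. This is the content of our first result.

\begin{theorem}[Dimension rigidity]\label{thm:rigidity}
Let $\Gamma<G$ be geometrically finite and let $d=\dim\Lambda$.
\begin{itemize}
\item[(i)] If $\F=\C$ and $d\ge n$, then $\dim_H\Lambda\ge d+1$.
\item[(ii)] If $\F=\Hq$ and $d\ge 3n$, then $\dim_H\Lambda\ge d+3$.
\end{itemize}
In either case, equality holds if and only if $\Gamma$ preserves a totally geodesic subspace $\Hyp^k_\F\subseteq X$ and acts on it with finite covolume.
\end{theorem}

The threshold in (i) is optimal, since a lattice acting on $\Hyp^n_\R\subseteq\Hyp^n_\C$ has $\dim_H\Lambda=\dim\Lambda=n-1$. We do not claim that the threshold in (ii) is optimal.

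\subsection{Cohomological dimension}

Homology in high degree forces a large critical exponent. In rank one symmetric spaces, bounds of this type were obtained by Shalom \cite{Shalom} for edge groups of splittings of lattices, by Carron--Pedon \cite{CP} through the spectrum on differential forms, and by Connell--Farb--McReynolds \cite{CFM} through the barycenter method. Carron \cite{Carron} proved rigidity in the borderline case for real hyperbolic manifolds. Theorem~\ref{thm:rigidity} decides the borderline case for convex cocompact complex hyperbolic groups in every degree above the middle one. Since it concerns the virtual cohomological dimension, the statement covers arbitrary coefficient modules.

\begin{corollary}\label{cor:vcd}
Let $\Gamma<\mathrm{PU}(n,1)$ be convex cocompact, with $q=\vcd\Gamma>n$. Then $\delta(\Gamma)\ge q$. Equality holds if and only if $q$ is even and $\Gamma$ acts cocompactly on a totally geodesic subspace $\Hyp^{q/2}_\C$.
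\end{corollary}

For $2\le q\le n$, the sharp bound is $\delta(\Gamma)\ge q-1$, and its extremals are given by the theorem of Bonk--Kleiner. The groups attaining these bounds are therefore now known for every $q\geq2$.

\subsection{General position and the domain of discontinuity}

We deduce Theorem~\ref{thm:rigidity} from a result on the way $\Lambda$ sits in the sphere. Set
\[
e=\dim_\R\F,\qquad D=\dim\partial X=en-1,\qquad Q=\dim_H\partial X=en+e-2 .
\]
We call a closed subset of $\partial X$ \emph{$c$-avoidable} if every continuous map from a compact polyhedron of dimension at most $c$ to $\partial X$ is a uniform limit of continuous maps which miss this subset.

\begin{theorem}[General position at the critical dimension]\label{thm:avoid}
Let $1\le c\le n-1$ be an integer, and let $\Gamma<G$ be non-elementary and geometrically finite, with $\delta(\Gamma)\le Q-c$. Then exactly one of the following holds.
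\begin{itemize}
\item[(a)] $\Gamma$ preserves a totally geodesic subspace $\Hyp^k_\F$ of real codimension $c$ and acts on it with finite covolume.
\item[(b)] $\Lambda$ is $c$-avoidable. In particular, $\dim\Lambda\le D-c-1$ and the domain of discontinuity $\partial X\setminus\Lambda$ is $(c-1)$-connected.
\end{itemize}
\end{theorem}

For $\delta(\Gamma)<Q-c$ this follows from Gromov's argument, and the new case is $\delta(\Gamma)=Q-c$. That case is exactly the one needed to exploit Corlette's gap theorem \cite{Corlette,CI}, according to which a geometrically finite subgroup of $\mathrm{PSp}(n,1)$ is either a lattice or satisfies $\delta(\Gamma)\le4n=Q-2$.

\begin{corollary}\label{cor:quat}
Let $n\ge3$, and let $\Gamma<\mathrm{PSp}(n,1)$ be geometrically finite and not a lattice. Then its domain of discontinuity is simply connected and $\dim\Lambda\le4n-4$. If $\Gamma$ is convex cocompact, then $\vcd\Gamma\le 4n-3$.
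\end{corollary}

For convex cocompact groups, this extends the vanishing of homology in degree $4n-1$, proved in \cite{CP,CFM}, to degree $4n-2$.

The proof of Theorem~\ref{thm:avoid} begins as in Gromov's work: we make the polyhedron horizontal and translate it at random. At the critical dimension this leaves finitely many intersections with $\Lambda$, and the task is to remove them. When $\Gamma$ is Zariski dense, ergodicity of the frame flow reproduces each local configuration near a typical point, at arbitrarily small scales and in every rotated position. We use this to show that a non-removable intersection would be an accumulation point of other intersections. This step is related to Besicovitch's condensation directions \cite{Bes}, and to the theorems of Ero\u{g}lu \cite{Eroglu} and Farkas \cite{Farkas} on projections of self-similar sets with dense rotations.

\subsection{Organization of the paper}

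Section~\ref{sec:prelim} states the results that we use from the literature. Section~\ref{sec:typical} describes blow-ups of the limit set, and Section~\ref{sec:generic} its intersections with generic translates of a Lipschitz map. These intersections are removed in Section~\ref{sec:remove}. Section~\ref{sec:proofs} treats groups which are not Zariski dense and proves the statements above.

\section{Preliminaries}\label{sec:prelim}

Throughout, we fix $m=n-1$, an integer $1\le c\le m$, and $p=Q-c$.

\subsection{The boundary at infinity}

We identify $\partial X$ with $N\cup\{\infty\}$, where $N=\F^m\times\Imm\F$ has the group law
\[
(z,t)\cdot(w,s)=(z+w,\ t+s+2\Imm\langle z,w\rangle),\qquad \langle z,w\rangle=\textstyle\sum_i\bar z_iw_i .
\]
The gauge $\|(z,t)\|=(|z|^4+|t|^2)^{1/4}$ defines the left-invariant metric $\rho(x,y)=\|x^{-1}y\|$. On bounded subsets of $N$ it is bi-Lipschitz equivalent to a visual metric. We write $B(x,r)$ for closed $\rho$-balls, $B_r=B(0,r)$, and $\haus^p$ for the Hausdorff measure of $\rho$. Lebesgue outer measure is denoted by $|\cdot|$. On $N$ it is invariant under left and right translations.

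The group $G$ acts on $\partial X$, and its compact subsets act by uniformly bi-Lipschitz maps of the visual metric. It contains the following transformations fixing $\infty$:
\begin{itemize}
\item the left translations, which we identify with the elements of $N$;
\item the dilations $a_r(z,t)=(rz,r^2t)$, which are automorphisms of $N$ multiplying $\rho$ by $r$ and Lebesgue measure by $r^Q$;
\item the \emph{rotations} $(z,t)\mapsto(\kappa z,t)$, where $\kappa$ belongs to $\mathrm U(m)$ or $\mathrm{Sp}(m)$, respectively.
\end{itemize}
Every element of $G$ fixing $0$ has the form $u\,b\,a_s$, where $b$ fixes $0$ and $\infty$ and commutes with the dilations, and $a_r^{-1}ua_r\to1$ as $r\to0$.

We regard $\F^m$ as the subset $\F^m\times\{0\}$ of $N$. A real linear subspace $V\subseteq\F^m$ is \emph{isotropic} if $\Imm\langle\cdot,\cdot\rangle$ vanishes on it. In this case $V$ is a subgroup of $N$, on which the group law is addition and $\rho$ is the Euclidean distance. We put $V_R=V\cap B_R$. An orthonormal basis of $V$ is also orthonormal over $\F$. Hence the rotations act transitively on the isotropic subspaces of a given dimension, and each such subspace lies in an isotropic subspace of dimension $m$.

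\subsection{Lipschitz maps into the boundary}

We need two facts about maps into $(N,\rho)$.

\begin{theorem}[Pansu \cite{Pansu}]\label{thm:pansu}
Let $\varphi$ be a Lipschitz map from an open subset of $\R^c$ to $N$. For almost every $z$ there is a linear map $D\varphi_z\colon\R^c\to\F^m$ with isotropic image such that
\[
\rho\bigl(\varphi(z+h),\ \varphi(z)\cdot D\varphi_z(h)\bigr)=o(|h|)\qquad\text{as }h\to0 .
\]
\end{theorem}

The differential does not change when $\varphi$ is replaced by a left translate $g\varphi$.

\begin{theorem}[Horizontal approximation, Gromov {\cite[Section 4.4]{Gromov}}]\label{thm:approx}
Let $P$ be a compact polyhedron of dimension at most $m$. Every continuous map $P\to N$ is a uniform limit of continuous maps which are Lipschitz on each simplex of some triangulation of $P$.
\end{theorem}

Gromov's theorem provides piecewise smooth horizontal approximations whenever there is an $m$-dimensional isotropic subspace $V$ which is \emph{regular}. This means that $w\mapsto\Imm\langle\cdot,w\rangle|_V$ maps $\F^m$ onto $\operatorname{Hom}_\R(V,\Imm\F)$, which clearly holds for $V=\R^m$. See Gruber \cite{Gruber} for an account including the quaternionic Heisenberg groups. For $\F=\C$ the statement also follows, by induction over the skeleta of a fine triangulation, from the Lipschitz extension theorem of Wenger--Young \cite{WY}.

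\subsection{Geometrically finite groups}\label{subsec:gf}

A discrete group $\Gamma<G$ is \emph{geometrically finite} if $\Lambda$ consists of conical limit points and bounded parabolic points. The latter form a countable set. Such a group is finitely generated, hence virtually torsion-free, and it is a lattice if $\Lambda=\partial X$; see \cite{Bowditch}.

Let $\Gamma$ be non-elementary and geometrically finite, and write $\delta=\delta(\Gamma)$. Fix a point $o$ on the geodesic joining $0$ to $\infty$, and let $\mu$ be the Patterson--Sullivan probability measure at $o$. For $R>0$, let $\Lambda^R$ be the set of $x\in\Lambda$ such that the ray $[o,x)$ passes within distance $R$ of infinitely many points of $\Gamma o$. The conical limit set is $\bigcup_{R\in\mathbb N}\Lambda^R$. By Sullivan's shadow lemma, see \cite{Roblin}, the upper $\delta$-density of $\mu$ is bounded below on $\Lambda^R$ by a positive constant. The $5r$-covering lemma therefore gives
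\begin{equation}\label{eq:shadow}
\haus^\delta_{\rm vis}(E)\le C_R\,\mu(E)\qquad\text{for every }E\subseteq\Lambda^R,
\end{equation}
where $\haus^\delta_{\rm vis}$ is the Hausdorff measure of the visual metric.

We define the set of \emph{frames} by
\[
\Fr=\{f\in G: f(0)\in\Lambda\text{ and }f(\infty)\in\Lambda\}.
\]
The Bowen--Margulis--Sullivan measure on $\Gamma\backslash G$ has support $\Gamma\backslash\Fr$ and is invariant under the frame flow $\Gamma f\mapsto\Gamma fa_r$. In Hopf coordinates it is equivalent to the product of $\mu\otimes\mu$, on the pairs $(f(0),f(\infty))$, with a Haar measure on the stabilizer of $0$ and $\infty$.

\begin{theorem}[Corlette--Iozzi \cite{CI}, Winter \cite{Winter}]\label{thm:winter}
Let $\Gamma<G$ be torsion-free, geometrically finite and Zariski dense. Then the Bowen--Margulis--Sullivan measure on $\Gamma\backslash G$ is finite, and the frame flow is mixing, hence ergodic.
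\end{theorem}

\section{Blow-ups at typical points}\label{sec:typical}

In Sections~\ref{sec:typical}--\ref{sec:remove} we assume that $\Gamma$ is torsion-free, geometrically finite and Zariski dense, and that $\delta\le p$. After a conjugation, $0,\infty\in\Lambda$. We put $\Lambda^\circ=\Lambda\setminus\{\infty\}$. Then $x\kappa\in\Fr$ for every $x\in\Lambda^\circ$ and every rotation $\kappa$. In particular, $1\in\Fr$.

\begin{definition}[Typical points]
A point $x\in\Lambda^\circ$ is \emph{typical} if for every $f\in\Fr$ there are $r_j\to0$ and $\gamma_j\in\Gamma$ such that $\gamma_j\,x\,a_{r_j}\to f$ in $G$. The set of typical points is denoted by $\Lambda_*$.
\end{definition}

\begin{proposition}\label{prop:typical}
Bounded subsets of $\Lambda^\circ$ have finite $\haus^p$-measure, and $\haus^p(\Lambda^\circ\setminus\Lambda_*)=0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:winter} and the ergodic theorem, almost every $h\in\Fr$ has the property that $\Gamma ha_r$ accumulates at every point of $\Gamma\backslash\Fr$ as $r\to0$. Take such an $h$ with $x=h(0)\neq\infty$. We claim that $x$ is typical. Since $h^{-1}x$ fixes $0$, we can write $x=h\,u\,b\,a_s$ as in Section~\ref{sec:prelim}. Given $f\in\Fr$, we have $fb^{-1}\in\Fr$, so there are $r_j\to0$ and $\gamma_j\in\Gamma$ with $\gamma_jha_{r_j}\to fb^{-1}$. Then
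\[
\gamma_j\,x\,a_{r_j/s}=(\gamma_jha_{r_j})(a_{r_j}^{-1}ua_{r_j})\,b\longrightarrow f .
\]
This proves the claim, and hence $\mu(\Lambda^\circ\setminus\Lambda_*)=0$. By \eqref{eq:shadow}, and since the non-conical limit points are countable, $\haus^\delta_{\rm vis}(\Lambda^\circ\setminus\Lambda_*)=0$.

If $x$ is typical, the choice $f=1$ shows that the distance from $xa_{r_j}o$ to $\gamma_j^{-1}o$ tends to zero. The points $xa_{r_j}o$ converge to $x$ along a geodesic, so their distance to the ray $[o,x)$ also tends to zero. Thus $\Lambda_*\subseteq\Lambda^1$, and \eqref{eq:shadow} gives $\haus^\delta_{\rm vis}(\Lambda_*)<\infty$. Since $\delta\le p$, both assertions follow.
\end{proof}

The same choice $f=1$ provides scales at which $\Lambda$ resembles the fixed compact set $\Lambda_0=\Lambda\cap B_6$.

\begin{lemma}\label{lem:scales}
Suppose that $\haus^p(\Lambda^\circ)>0$. There is $\beta>0$ such that, for every $x\in\Lambda_*$ and $\eta\in(0,1)$, there are arbitrarily small $r>0$ with
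\begin{equation}\label{eq:scales}
\haus^p(\Lambda\cap B(x,r))\ge\beta r^p,\qquad
\Lambda\cap B(x,5r)\subseteq x\cdot a_r(\Lambda_0\cdot B_\eta).
\end{equation}
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $\Lambda$ is minimal, so finitely many translates of $\Lambda\cap B_{1/2}$ cover $\Lambda$. Therefore $\haus^p(\Lambda\cap B_{1/2})>0$. For $f$ in a small neighbourhood of $1\in G$, the map $f^{-1}$ sends $B_{1/2}$ into $B_1$ with a uniform bi-Lipschitz constant. Hence $\haus^p(f^{-1}\Lambda\cap B_1)\ge\beta$ for a constant $\beta>0$. If $f$ is close enough to $1$, then it also moves each point of $B_5$ by at most $\eta$, and so $f^{-1}\Lambda\cap B_5\subseteq\Lambda_0\cdot B_\eta$.

Since $x$ is typical, we can take $f=\gamma xa_r$ with $\gamma\in\Gamma$ and $r$ arbitrarily small. As $xa_r(f^{-1}\Lambda)=\gamma^{-1}\Lambda=\Lambda$, applying $xa_r$ gives \eqref{eq:scales}.
\end{proof}

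\section{Intersections with generic translates}\label{sec:generic}

In this section, $\sigma\subseteq\R^c$ is a compact convex set, possibly with empty interior, and $\varphi\colon\sigma\to N$ is Lipschitz.

\subsection{A kinematic inequality}

The first lemma is the integral-geometric estimate underlying Gromov's inequality.

\begin{lemma}\label{lem:kinematic}
Let $A\subseteq\sigma$ be a Lebesgue null set. For almost every $g\in N$, the set $\{z\in\sigma:g\varphi(z)\in\Lambda\}$ is finite, is disjoint from $A$, and is mapped by $g\varphi$ into $\Lambda_*$.
\end{lemma}

\begin{proof}
We show that, for every cube $I\subseteq\R^c$ and every $E\subseteq N$ with $\haus^p(E)<\infty$,
\begin{equation}\label{eq:kinematic}
\int_N^*\#\{z\in I\cap\sigma: g\varphi(z)\in E\}\,dg\le C\,|I|\,\haus^p(E).
\end{equation}
Here and below in this proof, $C$ depends only on $N$ and the Lipschitz constant of $\varphi$.

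Let $\eta>0$ be smaller than the side of $I$. Cover $E$ by balls $B(x_i,r_i)$ with $0<r_i\le\eta$ and $\sum_ir_i^p\le C\haus^p(E)+\eta$. For each $i$, divide $I$ into at most $C|I|r_i^{-c}$ cubes $J$ of side at most $r_i$, and choose $z_J\in J\cap\sigma$ whenever this set is nonempty. If $g\varphi(J\cap\sigma)$ meets $B(x_i,r_i)$, then left invariance of $\rho$ gives
\[
g\in B(x_i,Cr_i)\cdot\varphi(z_J)^{-1}.
\]
This set has measure at most $Cr_i^Q$. Let $F_\eta$ be the sum of the indicator functions of all these sets. Since $Q-c=p$,
\[
\int_N F_\eta\,dg\le C|I|\sum_ir_i^{p}.
\]
If $g\varphi$ maps $l$ distinct points of $I\cap\sigma$ into $E$, then $F_\eta(g)\ge l$ for all small $\eta$, because no cube $J$ contains two of them. Fatou's lemma, along a sequence $\eta\to0$, proves \eqref{eq:kinematic}.

As $g$ ranges over a bounded set, $g\varphi(\sigma)$ meets only a bounded part $E$ of $\Lambda^\circ$. By Proposition~\ref{prop:typical} we have $\haus^p(E)<\infty$ and $\haus^p(E\setminus\Lambda_*)=0$. Applying \eqref{eq:kinematic} to $E$ and to $E\setminus\Lambda_*$ proves the first and third assertions. The second follows by covering $A$ with countably many cubes of arbitrarily small total volume.
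\end{proof}

\subsection{Visible differentials}

We next compare $\varphi$ with its differentials.

\begin{definition}
A linear map $L\colon\R^c\to\F^m$ with isotropic image $V$ is \emph{visible} if the set
\[
\Lambda^\circ\cdot V=\{g\in N: gV\cap\Lambda\ne\varnothing\}
\]
has positive Lebesgue measure.
\end{definition}

A visible map is injective. Indeed, if $\dim V<c$, then each ball $V_R$ is a Lipschitz image of a null convex subset of $\R^c$, and Lemma~\ref{lem:kinematic} shows that almost every translate of it misses $\Lambda$.

\begin{lemma}\label{lem:visible}
Let $A$ be the set of interior points of $\sigma$ at which $\varphi$ is differentiable and the differential is not visible. Then $g\varphi(A)\cap\Lambda_*=\varnothing$ for almost every $g\in N$.
\end{lemma}

\begin{proof}
If $\haus^p(\Lambda^\circ)=0$, this follows from \eqref{eq:kinematic}. Otherwise, fix a bounded set $E\subseteq\Lambda_*$ and $\varepsilon>0$. It suffices to prove that
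\begin{equation}\label{eq:goal}
|E\cdot\varphi(A)^{-1}|\le C\varepsilon
\end{equation}
with $C$ independent of $\varepsilon$.

For $z\in A$, let $T_z$ be the image of the closed unit ball of $\R^c$ under $D\varphi_z$. As $\eta\downarrow0$, the compact sets $\Lambda_0\cdot B_{2\eta}\cdot T_z$ decrease to the null set $\Lambda_0\cdot T_z$. Hence the sets
\[
A_\eta=\{z\in A: |\Lambda_0\cdot B_{2\eta}\cdot T_z|<\varepsilon\}
\]
increase to $A$. For $\tau\in(0,1)$, let $A_{\eta,\tau}$ consist of those $z\in A_\eta$ for which
\[
\rho\bigl(\varphi(z+h),\varphi(z)\cdot D\varphi_z(h)\bigr)\le\eta|h|
\qquad\text{whenever }|h|\le\tau\text{ and }z+h\in\sigma .
\]
These sets increase to $A_\eta$ as $\tau\downarrow0$. Lebesgue outer measure is continuous along increasing sequences of sets. It is therefore enough to prove \eqref{eq:goal} for $A_{\eta,\tau}$ in place of $A$, with $C$ independent also of $\eta$ and $\tau$.

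By Lemma~\ref{lem:scales} and the $5r$-covering lemma, there are countably many disjoint balls $B(x_i,r_i)$, with $x_i\in E$ and $r_i<\tau$, which satisfy \eqref{eq:scales} and such that the balls $B(x_i,5r_i)$ cover $E$. By Proposition~\ref{prop:typical},
\[
\sum_ir_i^p\le\beta^{-1}\haus^p\bigl(\Lambda\cap(E\cdot B_1)\bigr)<\infty,
\]
and this bound does not depend on $\varepsilon,\eta,\tau$.

Fix $i$ and write $r=r_i$. Cover $A_{\eta,\tau}$ by at most $Cr^{-c}$ Euclidean balls of radius $r$ with centres in $A_{\eta,\tau}$. Let $z$ be one of the centres, let $z'\in\sigma$ satisfy $|z'-z|\le r$, and let $y\in\Lambda\cap B(x_i,5r)$. Then
\[
y\in x_i\cdot a_r(\Lambda_0\cdot B_\eta),\qquad \varphi(z')\in\varphi(z)\cdot a_r(T_z\cdot B_\eta).
\]
Both $T_z$ and $B_\eta$ are invariant under inversion, and $B_\eta\cdot B_\eta\subseteq B_{2\eta}$. Thus
\[
y\cdot\varphi(z')^{-1}\in x_i\cdot a_r(\Lambda_0\cdot B_{2\eta}\cdot T_z)\cdot\varphi(z)^{-1}.
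\]
The set on the right has measure less than $\varepsilon r^Q$. Summing over the centres and over $i$ gives
\[
|E\cdot\varphi(A_{\eta,\tau})^{-1}|\le C\varepsilon\sum_ir_i^{Q-c}\le C'\varepsilon,
\]
as required.
\end{proof}

The boundary of $\sigma$ is null, and so is the set where $\varphi$ is not differentiable, by Theorem~\ref{thm:pansu}. The two lemmas therefore have the following consequence.

\begin{corollary}\label{cor:generic}
For almost every $g\in N$, there are only finitely many $z\in\sigma$ with $g\varphi(z)\in\Lambda$. Each of them is an interior point of $\sigma$ in $\R^c$, at which $g\varphi$ has a visible differential and takes a value in $\Lambda_*$.
\end{corollary}

\section{Removal of isolated intersections}\label{sec:remove}

We call a continuous map from a closed disc to $\partial X$ \emph{stable} if every continuous map sufficiently close to it, in the uniform distance, meets $\Lambda$. The stable maps form an open set. This set is invariant under composition with elements of $\Gamma$ and under reparametrization of the disc. A map of the $0$-sphere is null-homotopic if its two values can be joined by a path.

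\subsection{Isotropic discs}

The next proposition is the main step of the proof.

\begin{proposition}\label{prop:linear}
Let $x\in\Lambda_*$, let $V$ be an isotropic subspace of dimension $c$, and let $R>0$. If $xV_R\cap\Lambda=\{x\}$, then the sphere $x\cdot\partial V_R$ is null-homotopic in $N\setminus\Lambda$.
\end{proposition}

\begin{proof}
Suppose that it is not. Then the map
\[
\psi\colon V_R\to N,\qquad\psi(v)=x\cdot v,
\]
is stable. Indeed, a sufficiently close map takes values in $N$, and its restriction to $\partial V_R$ is homotopic in $N\setminus\Lambda$ to that of $\psi$. If it missed $\Lambda$, it would provide a null-homotopy.

\smallskip
\emph{Step 1: a second limit point in a horizontal direction.}
Let $S=\{w\in\F^m:|w|=R\}$. This sphere contains $\partial V_R$ and has dimension $em-1>c-1$, so $\partial V_R$ is null-homotopic in $S$. Hence $x\cdot S$ must meet $\Lambda$. Fix $w\in S$ such that $x'=x\cdot w\in\Lambda$.

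\smallskip
\emph{Step 2: rotation of the stable disc.}
Choose a rotation $\kappa$ such that $v_0=\kappa^{-1}w$ belongs to $V$. Since $x$ is typical and $x\kappa^{-1}\in\Fr$, there are $r_j\to0$ and $\gamma_j\in\Gamma$ with $\gamma_jxa_{r_j}\kappa\to x$. In other words, the maps
\[
V_R\ni v\longmapsto\gamma_j\bigl(x\cdot\kappa(r_jv)\bigr)
\]
converge uniformly to $\psi$. They are therefore stable for large $j$. Fix such a $j$ with $r=r_j<1$. By $\Gamma$-invariance of stability, the map $v\mapsto x\cdot\kappa v$ is stable on $V_{rR}$.

\smallskip
\emph{Step 3: change of centre.}
Put $f=x'\kappa\in\Fr$ and $\Delta=V_{rR}-v_0$. Since $|v_0|=R>rR$, the disc $\Delta\subseteq V$ does not contain $0$. As $\kappa V$ is an abelian subgroup containing $w$, we have
\[
f(v-v_0)=x\cdot w\cdot(\kappa v-w)=x\cdot\kappa v\qquad\text{for }v\in V .
\]
By Step 2, the restriction $f|_\Delta$ is stable.

\smallskip
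\emph{Step 4: accumulation of intersections.}
Since $x$ is typical, there are $s_j\to0$ and $\gamma_j'\in\Gamma$ with $\gamma_j'xa_{s_j}\to f$. For large $j$, the set $\gamma_j'(x\cdot(s_j\Delta))$ meets $\Lambda$, and hence so does $x\cdot(s_j\Delta)$. But $s_j\Delta\subseteq V_R\setminus\{0\}$ for large $j$. This contradicts $xV_R\cap\Lambda=\{x\}$.
\end{proof}

\begin{remark}
Step 2 uses the frame flow, and not only the geodesic flow. It fails for a lattice acting on a proper subspace $\Hyp^k_\F$, whose limit set has the same tangent directions at all scales. Such a limit set does have isolated non-removable intersections with transverse isotropic discs of complementary dimension.
\end{remark}

\subsection{Lipschitz discs}

We now transfer the null-homotopy to Lipschitz maps.

\begin{proposition}\label{prop:remove}
Let $\varphi$ be a Lipschitz map from a neighbourhood of $z\in\R^c$ to $N$. Suppose that $x=\varphi(z)\in\Lambda_*$ and that $\varphi$ has a visible differential $L$ at $z$. Then, for every $\varepsilon>0$, there is a solid ellipsoid $W'$ centred at $z$, of diameter less than $\varepsilon$, such that $\varphi|_{\partial W'}$ extends to a continuous map $W'\to B(x,\varepsilon)\setminus\Lambda$.
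\end{proposition}

\begin{proof}
The map $L$ is injective. Let $V$ be its image. The translates $gV$ meet $\Lambda$ for a set of $g$ of positive measure. By Lemma~\ref{lem:kinematic}, applied to $L$ on an exhausting sequence of balls, we can choose such a $g$ so that $gV\cap\Lambda$ is locally finite and contained in $\Lambda_*$. Take $x_1\in gV\cap\Lambda$. Then $x_1V=gV$, and $x_1V_R\cap\Lambda=\{x_1\}$ for some $R>0$.

By Proposition~\ref{prop:linear}, the sphere $x_1\cdot\partial V_R$ is null-homotopic in a compact set $K\subseteq N\setminus\Lambda$. We enlarge $K$ so that it contains a neighbourhood of this sphere. Put $W=L^{-1}(V_R)$.

Since $x$ is typical, there are $r_j\to0$ and $\gamma_j\in\Gamma$ such that $f_j=\gamma_jxa_{r_j}\to x_1$. By differentiability, the maps
\[
\varphi_j(h)=a_{r_j}^{-1}\bigl(x^{-1}\cdot\varphi(z+r_jh)\bigr)
\]
converge to $L$ uniformly on $W$. Consequently,
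\[
\gamma_j\bigl(\varphi(z+r_jh)\bigr)=f_j(\varphi_j(h))\longrightarrow x_1\cdot L(h)
\]
uniformly on $W$. For large $j$, the restrictions of these two maps to $\partial W$ are joined by a straight-line homotopy in $K$. It follows that $\varphi$, restricted to $z+r_j\partial W$, is null-homotopic in
\[
\gamma_j^{-1}K=x\cdot a_{r_j}(f_j^{-1}K).
\]
This set misses $\Lambda$. For large $j$ the sets $f_j^{-1}K$ lie in a fixed bounded subset of $N$, and so $\gamma_j^{-1}K\subseteq B(x,\varepsilon)$. We take $W'=z+r_jW$ with $j$ large.
\end{proof}

\begin{theorem}\label{thm:dense}
Let $\Gamma<G$ be geometrically finite and Zariski dense, let $1\le c\le n-1$, and suppose that $\delta(\Gamma)\le Q-c$. Then $\Lambda$ is $c$-avoidable.
\end{theorem}

\begin{proof}
Passing to a torsion-free subgroup of finite index preserves the hypotheses and the limit set. We may therefore use the standing assumptions of Section~\ref{sec:typical}.

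Let $P$ be a compact polyhedron of dimension at most $c$, and consider a continuous map $P\to\partial X$. Since $c<D$, a small perturbation makes it miss $\infty$. By Theorem~\ref{thm:approx}, we can approximate it by a map $\varphi\colon P\to N$ which is Lipschitz on each simplex of a triangulation. Choose $g\in N$, arbitrarily close to $0$, such that Corollary~\ref{cor:generic} holds on every simplex.

The set $(g\varphi)^{-1}(\Lambda)$ is finite and lies in the interiors of $c$-simplices. At each of its points $z$, Proposition~\ref{prop:remove} applies to $g\varphi$. Given $\varepsilon>0$, choose the ellipsoids $W'$ pairwise disjoint, inside the open simplices, and so small that $g\varphi(W')\subseteq B(g\varphi(z),\varepsilon)$. Replace $g\varphi$ on each of them by the extension given by the proposition. The resulting continuous map misses $\Lambda$ and is within $2\varepsilon$ of $g\varphi$.
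\end{proof}

\section{Rigidity of limit sets}\label{sec:proofs}

We no longer assume that $\Gamma$ is Zariski dense.

\subsection{Avoidable sets}

We record the standard topological consequences of avoidability.

\begin{lemma}\label{lem:topology}
Let $Z\subseteq\partial X$ be a nonempty closed $c$-avoidable set, where $1\le c\le n-1$. Then $\dim Z\le D-c-1$, and $\partial X\setminus Z$ is $(c-1)$-connected.
\end{lemma}

\begin{proof}
Let $U\subseteq\partial X$ be open and let $j\le c$. A class in $H_j(U,U\setminus Z;\Z)$ is carried by a map of a compact $j$-dimensional polyhedral pair into $(U,U\setminus Z)$. A sufficiently close approximation missing $Z$ is homotopic to it as a map of pairs. Thus the class vanishes. By Alexander duality, the compactly supported \v{C}ech cohomology $\check H^i_c(Z\cap U;\Z)$ vanishes for all $i\ge D-c$ and all $U$. The integral cohomological dimension of $Z$ is therefore at most $D-c-1$. It equals $\dim Z$ by Alexandroff's theorem on finite-dimensional compacta; see \cite{Dran}.

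For $j\le c-1$, a map from the $j$-sphere to $\partial X\setminus Z$ extends to a map from the $(j+1)$-ball to the sphere $\partial X$. Approximate the extension by a map missing $Z$. If the approximation is close enough, its boundary values are homotopic in $\partial X\setminus Z$ to the given map. Hence the given map is null-homotopic in $\partial X\setminus Z$.
\end{proof}

\subsection{Reduction to Zariski dense groups}

We use two results of Chen--Greenberg \cite{CG}. First, a complete totally geodesic submanifold of $X$ is congruent to a standard $\Hyp^k_\R$, $\Hyp^k_\C$ or, when $\F=\Hq$, $\Hyp^k_\Hq$, with $k\le n$, or else it lies in a copy of $\Hyp^1_\F$. Second, a non-elementary discrete subgroup of $G$ preserving no proper totally geodesic submanifold is Zariski dense.

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
In case (a), $\Lambda$ is a sphere of dimension $D-c$. By Lemma~\ref{lem:topology}, the alternatives exclude each other, and it remains to prove that $\Lambda$ is $c$-avoidable unless (a) holds. We may assume that $\infty\in\Lambda$.

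Suppose first that $\delta(\Gamma)<p$. Then $\haus^p(\Lambda\cap N)=0$. The proof of \eqref{eq:kinematic} does not involve $\Gamma$, so this inequality shows that almost every translate of a map provided by Theorem~\ref{thm:approx} on a polyhedron of dimension at most $c$ misses $\Lambda$. Hence $\Lambda$ is $c$-avoidable.

Suppose now that $\delta(\Gamma)=p$. Let $Y$ be the smallest complete totally geodesic submanifold whose boundary contains $\Lambda$. It is $\Gamma$-invariant, and
\[
\dim_H\partial Y\ge p\ge Q-n+1=(e-1)(n+1).
\]
This excludes $\Hyp^k_\R$, whose boundary has Hausdorff dimension at most $n-1$, and the subspaces of $\Hyp^1_\F$, for which the bound is $2(e-1)$. When $\F=\Hq$ it also excludes $\Hyp^k_\C$, for which the bound is $2n$. Thus $Y=\Hyp^k_\F$ with $2\le k\le n$.

The restriction of $\Gamma$ to $Y$ is discrete, since it acts properly on $Y$. It has limit set $\Lambda$ and critical exponent $p$, and it is geometrically finite. Any invariant totally geodesic submanifold contains $\Lambda$ in its boundary. By minimality of $Y$, the restricted group is therefore Zariski dense in the identity component of $\operatorname{Isom}(Y)$. Put
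\[
c'=\dim_H\partial Y-p=c-e(n-k).
\]
Then $0\le c'\le n-1-e(n-k)\le k-1$. If $c'\ge1$, Theorem~\ref{thm:dense}, applied in $Y$, shows that $\Lambda$ is $c'$-avoidable in $\partial Y$. If $c'=0$ and $\Lambda=\partial Y$, then the action on $Y$ has finite covolume, and (a) holds. If $c'=0$ and $\Lambda\ne\partial Y$, then $\Lambda$ is nowhere dense in $\partial Y$, as is every proper limit set, and so it is $0$-avoidable there.

We may thus assume that $\Lambda$ is $c'$-avoidable in $\partial Y$. Choose coordinates in which $\partial Y\setminus\{\infty\}$ is the linear subspace $N'=\F^{k-1}\times\Imm\F$, and write $N=N'\times\R^{e(n-k)}$ as a vector space. Any map from a compact polyhedron $P$ of dimension at most $c$ to $\partial X$ can be approximated by a piecewise linear map $(\psi_1,\psi_2)\colon P\to N'\times\R^{e(n-k)}$ in general position. Then $P'=\psi_2^{-1}(0)$ is a compact polyhedron of dimension at most $c'$. An arbitrarily small perturbation of $\psi_1|_{P'}$ misses $\Lambda$. By the Tietze theorem, it extends to an arbitrarily small perturbation $\tilde\psi_1$ of $\psi_1$ on $P$. The map $(\tilde\psi_1,\psi_2)$ misses $\Lambda$ on $P'$ and misses $\partial Y$ elsewhere. Hence $\Lambda$ is $c$-avoidable in $\partial X$.
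\end{proof}

\subsection{The equality case and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
In both cases the hypothesis reads $d\ge(e-1)n$, and the asserted bound is $d+e-1$. In particular, $\Gamma$ is non-elementary. If $\Gamma$ acts with finite covolume on $\Hyp^k_\F$, then $d=ek-1$ and $\dim_H\Lambda=ek+e-2$, so equality holds.

It remains to show that $\dim_H\Lambda\le d+e-1$ implies the existence of such a subspace. If $d=D$, then $\Lambda$ has an interior point. Hence $\Lambda=\partial X$ and $\Gamma$ is a lattice. Otherwise $c=D-d$ satisfies $1\le c\le n-1$, and
\[
\delta(\Gamma)=\dim_H\Lambda\le d+e-1=Q-c .
\]
Alternative (b) of Theorem~\ref{thm:avoid} would give $\dim\Lambda\le d-1$. Thus (a) holds.
\end{proof}

If $\Gamma$ is non-elementary and convex cocompact, then it is a hyperbolic group with boundary $\Lambda$, and the formula of Bestvina--Mess \cite{BM} gives
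\begin{equation}\label{eq:BM}
\vcd\Gamma=\dim\Lambda+1 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:vcd}]
By \eqref{eq:BM}, Theorem~\ref{thm:rigidity}(i) applies with $d=q-1$. In the equality case $\Lambda=\partial\Hyp^k_\C$, so $q=2k$. Moreover, $\Hyp^k_\C$ is the convex hull of $\Lambda$, on which $\Gamma$ acts cocompactly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quat}]
The assertions are clear for elementary groups. Otherwise, the gap theorem \cite{Corlette,CI} gives $\delta(\Gamma)\le Q-2$. Since $n\ge3$, we may apply Theorem~\ref{thm:avoid} with $c=2$. No quaternionic subspace has real codimension two, so (b) holds. Thus $\partial X\setminus\Lambda$ is simply connected and $\dim\Lambda\le D-3=4n-4$. The last assertion follows from \eqref{eq:BM}.
\end{proof}

\end{document}
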